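\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{sthm}{Theorem}[subsection]
\newtheorem{sprop}[sthm]{Proposition}
\newtheorem{slem}[sthm]{Lemma}
\newtheorem{sdefi}[sthm]{Definition}
\theoremstyle{definition}
\newtheorem{srem}[sthm]{Remark}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\ }

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Fp{\mathbb{F}_p}
\def\PP{\mathbb{P}}
\def\A{\mathbb{A}}
\def\Oc{\mathcal{O}}
\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Sc{\mathcal{S}}
\def\Mbar{\overline{\mathcal{M}}_{1,1}}
\def\Oh{\widehat{\Omega}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}

\title{Hodge cohomology of a smooth projective scheme over the integers}
\author{Claude}
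\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the fibres of a smooth projective scheme over $\Z$ need not all have the same Hodge numbers, and that this can happen at any prime. More precisely, every finite abelian group embeds in a Hodge cohomology group of such a scheme. For every prime $p$ we construct one whose fibre at $p$ has a non-degenerate Hodge--de Rham spectral sequence. We also give examples which are rational, and an example whose geometric genus jumps. An appendix contains the facts on blow-ups that we use.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the Hodge cohomology of schemes which are smooth and projective over $\Spec\Z$. We want to decide whether two basic theorems of characteristic zero remain true for them: the constancy of the Hodge numbers in a family, and the degeneration of the Hodge--de Rham spectral sequence (\cite{De68}~5.5).

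If $X$ is such a scheme, its Hodge cohomology groups are the finitely generated abelian groups $H^b(X,\Omega^a_X)$. For every prime $p$ there is an exact sequence
$$0\to H^b(X,\Omega^a)\otimes\Fp\to H^b(X_{\Fp},\Omega^a)\to H^{b+1}(X,\Omega^a)[p]\to 0 .$$
Thus $X_{\Fp}$ and $X_\Q$ have the same Hodge numbers if and only if these groups have no $p$-torsion. In that case the Hodge--de Rham spectral sequence of $X_{\Fp}$ degenerates at $E_1$, by semicontinuity of de Rham cohomology.

The first question is whether such torsion can exist. Over a $p$-adic ring it can, see for instance \cite{Suh} and \cite{BMS}~\S2. But those constructions do not give good reduction at all the other primes, and this is a severe requirement: Abrashkin \cite{Ab} and Fontaine \cite{Fo} proved that it forces $H^b(X_\Q,\Omega^a)=0$ for $a\ne b$ and $a+b\le3$. The problem of describing the smooth projective $\Z$-schemes is discussed in \cite{Ma}, \cite{Sch} and \cite{BMP}, and the last paper lists the few known kinds of examples. To our knowledge, no example with non-constant Hodge numbers appears in the literature. Our main result is that there is no restriction at all on the torsion.

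\begin{thm}\label{thm-torsion}
For every $n\ge5$ there is a smooth projective $\Z$-scheme $X_n$, with geometrically connected fibres of dimension $n$, which has the following property. For every integer $m\geq2$ such that $2m+11\le n$, the group $H^m(X_n,\Omega^{m+11})$ contains a subgroup isomorphic to
$$(\Z/m\Z)^{\binom{n-1}{2m+10}} .$$
In particular every finite abelian group embeds in a Hodge cohomology group of a smooth projective $\Z$-scheme, and the Hodge numbers of $X_n$ jump at every prime $p\le (n-11)/2$.
\end{thm}

We then turn to degeneration. By Deligne and Illusie \cite{DI}, the spectral sequence of $X_{\Fp}$ degenerates as soon as $p\ge\dim X_{\Fp}$. Petrov \cite{Pe} showed that a variety of dimension $p+1$ over $\overline{\mathbb F}_p$ may lift to the Witt vectors and still have a non-degenerate spectral sequence. We prove that even a smooth projective lifting to $\Z$ is not enough.

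\begin{thm}\label{thm-hdr}
Let $p$ be a prime and let $n\ge 2p+11$. Then the Hodge--de Rham spectral sequence of $X_n\otimes\Fp$ does not degenerate at $E_1$.
\end{thm}

The scheme $X_n$ is a compactification of the moduli space of $n$-pointed curves of genus one. It is built in Sections~\ref{sec-curves} and~\ref{sec-repr}. The idea of replacing curves with few special points by curves with an elliptic singularity is due to Smyth \cite{Sm}, who works over $\Z[1/6]$. Lekili and Polishchuk \cite{LP} constructed one of his spaces over $\Z$, and versions in which marked points may collide are studied by Blankers and Bozlee \cite{BB}. Since the primes $2$ and $3$ cannot be left out here, we prove all the properties that we need.

The torsion classes are constructed in Section~\ref{sec-ks}. One starts from Deligne's description \cite{De69} of the modular form $\Delta$ as a differential form on a power of the universal elliptic curve. The Kodaira--Spencer class acts on the cohomology of this power by an operator $\delta$ which has divided powers, and the torsion comes from the identity
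$$\delta\cdot\frac{\delta^{m-1}}{(m-1)!}=m\cdot\frac{\delta^m}{m!}.$$
The factorials are the ones familiar from the algebraic form of the Eichler--Shimura isomorphism, and powers of a Kodaira--Spencer class also play a central part in \cite{Pe}. What has to be shown is that the classes and the relation between them extend integrally to $X_n$, and that the classes do not vanish there.

We end with two examples in Section~\ref{sec-ex}. The first shows that jumping and non-degeneration occur, at any given finite set of primes, for a blow-up of $\PP^N_\Z$. The second concerns the structure sheaf.

\begin{thm}\label{thm-genus}
There is a smooth projective $\Z$-scheme $Y$ of relative dimension $22$ such that $H^{22}(Y,\Oc_Y)$ has non-zero $2$-torsion. The geometric genus of $Y_{\mathbb F_2}$ is larger than that of $Y_\Q$.
\end{thm}

We make no claim about torsion in Betti or crystalline cohomology, nor that our dimensions are the smallest possible.

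\subsection*{Conventions}

For algebraic spaces and stacks we follow \cite{St}. Differential forms on a smooth algebraic space over $\Z$ or over a field are relative to that base. For Weierstrass equations we use the notation $a_i$, $b_i$, $c_4$, $\Delta$ of \cite{Si}~III.1, and a Weierstrass cubic is allowed to be singular. A \emph{polygon} is a cycle of projective lines meeting in nodes, the irreducible nodal cubic being included.

\section{Curves with trivial dualizing sheaf}\label{sec-curves}

\subsection{Geometric description}

\begin{sdefi}
A proper curve over a field is \emph{minimal} if it is geometrically reduced, geometrically connected and Gorenstein, and if its dualizing sheaf is trivial.
\end{sdefi}

Smooth curves of genus one and polygons are minimal. Here is one more example. Take $l\ge1$ projective lines with coordinates $t_1,\dots,t_l$. Pinch their origins to a single point whose local ring consists of the tuples $(f_1,\dots,f_l)$ such that
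\begin{equation}\label{eq-star}
f_1(0)=\dots=f_l(0),\qquad f_1'(0)+\dots+f_l'(0)=0 .
\end{equation}
We call the resulting curve the \emph{star} $\Gamma_l$. Its singularity is Smyth's elliptic $l$-fold point. In the normalization, the local ring has colength $l$ and the conductor has colength $2l$, so $\Gamma_l$ is Gorenstein. Its dualizing sheaf is generated by the form equal to $du_a$ on the $a$-th line, where $u_a=1/t_a$. The translations $u_a\mapsto u_a+c_a$ and the simultaneous scalings of the $u_a$ are automorphisms of $\Gamma_l$.

The following result is in \cite{Sm}. We recall a proof, to make it clear that the characteristic plays no role.

\begin{sprop}\label{classification}
A minimal curve over an algebraically closed field is a smooth curve of genus one, a polygon or a star. The star $\Gamma_l$ is a local complete intersection if and only if $l\le4$.
\end{sprop}

\begin{proof}
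Let $C$ be minimal and singular, let $\nu:\widetilde C\to C$ be its normalization, and let $\mathfrak c=\sum n_x x$ be the conductor divisor. For a singular point $o$, let $r_o$ be the number of branches and $\delta_o\ge r_o-1$ the colength of its local ring in the normalization. As $C$ is Gorenstein, we have $\nu^*\omega_C=\omega_{\widetilde C}(\mathfrak c)$ and $\sum_{x\mapsto o}n_x=2\delta_o$. Every component of $\widetilde C$ meets $\mathfrak c$, so it is a projective line on which $\mathfrak c$ has degree $2$. In particular $n_x\le2$ and $\delta_o\le r_o$.

If $\delta_o=r_o-1$, the local ring consists of all the functions taking the same value on all branches. Then $n_x=1$ for $x$ above $o$, so $r_o=2$ and $o$ is a node. If this holds for every $o$, then $C$ is a polygon.

Suppose that $\delta_o=r_o$ for some $o$. Then $n_x=2$ for all $x$ above $o$. The components through these points contain no other point of $\mathfrak c$, so they make up the whole of $C$. A generator $\eta$ of $\omega_C$ restricts on each of them to $d(1/t_a)$, for a suitable coordinate $t_a$ vanishing above $o$. For $f\in\Oc_{C,o}$ the sum of the residues of $f\eta$ above $o$ is zero, so $f$ satisfies \eqref{eq-star}. Comparing colengths, we see that $C$ is a star.

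For $l\le3$ the star is a plane cubic: a cuspidal cubic, a conic with a tangent line, or three concurrent lines. For $l\ge3$ its singularity is the cone over $l$ points in general position in $\PP^{l-2}$, of embedding dimension $l-1$ and multiplicity $l$. For $l=4$ this is an intersection of two quadrics. For $l\ge5$ it is not a complete intersection, since $l<2^{l-2}$.
\end{proof}

\subsection{The Weierstrass cubic attached to a section}\label{par-weierstrass}

Let $\pi:C\to S$ be a proper flat family of minimal curves, of finite presentation. The sheaf $\lambda=\pi_*\omega_{C/S}$ is invertible and $\omega_{C/S}=\pi^*\lambda$. Let $s$ be a section contained in the smooth locus, so that $\lambda=s^*\Omega^1_{C/S}$.

For $j\ge1$ the group $H^1(\Oc(js))$ vanishes on the fibres, by duality. Hence $\pi_*\Oc(js)$ is locally free of rank $j$ and commutes with base change, and the usual construction (\cite{KM}~2.2) applies. Locally on $S$, given a generator $\eta$ of $\lambda$, there are functions $x$ and $y$ with poles of exact order $2$ and $3$ along $s$ which satisfy a Weierstrass equation. The invariant differential of this equation agrees with $\eta$ along $s$. The sections $1,x,y$ generate $\Oc(3s)$. They define a morphism
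$$\kappa_s:C\longrightarrow C_s$$
to a Weierstrass cubic over $S$, whose Hodge bundle is $\lambda$. We obtain sections $c_4$ of $\lambda^4$ and $\Delta$ of $\lambda^{12}$. The division polynomials
$$\psi_2=2y+a_1x+a_3,\qquad \psi_3=3x^4+b_2x^3+3b_4x^2+3b_6x+b_8$$
define global sections of $\pi^*\lambda^3(3s)$ and $\pi^*\lambda^8(8s)$ on $C$.

\begin{slem}\label{contraction}
Suppose that $S$ is the spectrum of an algebraically closed field.
\begin{itemize}
\item[(i)] The cubic $C_s$ is smooth, nodal or cuspidal according as $C$ is smooth, a polygon or a star. The morphism $\kappa_s$ identifies the connected component of $s$ in the smooth locus of $C$ with the smooth locus of $C_s$. It sends the rest of $C$ to the singular point.
\item[(ii)] The common zeros of $\psi_2$ and $\psi_3$ are the points sent to the singular point of $C_s$.
\end{itemize}
\end{slem}

\begin{proof}
(i) The smooth case is clear. Otherwise, a function with no pole outside $s$ is constant on the union of the components not containing $s$. It is therefore the same thing as a function on the projective line through $s$, with no other pole, which takes equal values at the two points lying over nodes (polygon) or has zero derivative at the origin (star).

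(ii) The leading coefficients at $s$ are $2$ and $3$, so $s$ is not a common zero. Any affine point of $C_s$ can be moved to $(0,0)$. Then $a_6=0$ and $\psi_2=a_3$ at this point, and if $a_3=0$ then $\psi_3=b_8=-a_4^2$. The point is singular exactly when $a_3=a_4=0$.
\end{proof}

\section{Representability}\label{sec-repr}

\subsection{A smooth algebraic space}

\begin{sdefi}
Let $n\ge5$. We denote by $W=W_n$ the stack over $\Z$ of families of minimal curves $C\to S$ with sections $s_0,\dots,s_{n-1}$ in the smooth locus, not necessarily disjoint, such that on every geometric fibre:
\begin{itemize}
\item[a)] the curve is a local complete intersection;
\item[b)] every irreducible component contains a marked point;
\item[c)] at least five of the marked points are distinct.
\end{itemize}
\end{sdefi}

We write $\kappa_i:C\to C_i$ for the morphism attached to $s_i$.

\begin{sprop}\label{smooth-space}
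The stack $W$ is a quasi-separated algebraic space, smooth of finite type and of relative dimension $n$ over $\Z$. The open subspace $M_{1,n}$ of smooth curves with $n$ distinct points is dense in every fibre. The locus of stars is closed and has codimension at least $2$ in every fibre.
\end{sprop}

\begin{proof}
The stack of proper, geometrically reduced, local complete intersection curves is algebraic, quasi-separated and smooth over $\Z$, and smooth curves are dense in each of its fibres (\cite{St}, chapter \emph{Moduli of Curves}). Being geometrically connected of arithmetic genus one is an open condition. Among such curves the minimal ones are those for which $\pi^*\pi_*\omega\to\omega$ is an isomorphism, which is again open. The stack $W$ is open in the $n$-th fibre power of the smooth locus of the universal curve. This gives algebraicity, smoothness and the density of $M_{1,n}$, hence also the dimension.

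By~\ref{classification}, the curves which occur are smooth Weierstrass cubics, polygons with at most $n$ sides and stars with at most four branches. They belong to finitely many families of finite type over $\Z$, so $W$ is quasi-compact.

\step{Triviality of automorphisms}
Let $(C,s_i)$ be an object of $W$ over an algebraically closed field $k$. Let $P$ be the \emph{set} of its marked points and $\eta$ a generator of $\omega_C$. For $a\ne b$ in $P$, the space $H^0(\Oc(a+b))$ has a basis $1,h_{ab}$, where $h_{ab}$ has a pole at both points and $\Res_a(h_{ab}\eta)=1$.

We claim that some $h_{ab}$ is not constant on $P\setminus\{a,b\}$. If not, we may assume that each $h_{ab}$ vanishes on this set. Let $a,b,c,d,e$ be distinct points of $P$. The function $h_{ab}h_{cd}$ is regular and vanishes at $e$, so it is zero. Hence $h_{ab}$ vanishes identically on the component through $c$, for every $c\in P\setminus\{a,b\}$. In particular the points of $P$ lie on distinct components. So $C$ has at least five components, and it is a polygon. Choose $a$ and $b$ on non-adjacent sides. On the side through $a$, the function $h_{ab}$ has one simple pole and vanishes at both nodes. This is absurd, and the claim follows.

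Let now $R$ be an artinian local $k$-algebra and $g$ an automorphism of $C_R$ fixing the marked points. We have $g^*\eta=u\eta$ with $u\in R^\times$, so $g^*h_{ab}=u^{-1}h_{ab}+c_{ab}$ with $c_{ab}\in R$. Evaluating at two marked points where some $h_{ab}$ takes different values, we get $u=1$. Evaluating at any third point, we then get $c_{ab}=0$ for all $a,b$. As $1/h_{ab}$ is a local parameter at $a$, the automorphism $g$ is the identity on the formal neighbourhood of every marked point, hence on an open neighbourhood of $P$. By b) this open set is schematically dense in $C_R$, so $g$ is the identity. The automorphism group schemes are therefore trivial, and $W$ is an algebraic space.

\step{The locus of stars}
By~\ref{contraction} it is defined by $c_4=\Delta=0$. An $n$-pointed star with $l$ branches is given by $n$ points on $l$ affine lines, modulo a free action of the group of translations and scalings, which has dimension $l+1$. So it depends on at most $n-2$ parameters.
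\end{proof}

The sections $c_4$ and $\Delta$ on $W$ do not depend on the marked point used to define them, since this is true on $M_{1,n}$.

\subsection{Properness}

Let $R$ be a discrete valuation ring, with uniformizer $\varpi$, fraction field $K$ and residue field $k$. Let $E$ be a smooth curve of genus one over $K$ with $n$ distinct rational points $s_i$. In this paragraph a \emph{model} is a family $\Cc$ of minimal curves over $R$ with generic fibre $E$, in which the $s_i$ extend to sections of the smooth locus meeting every component of the special fibre. A model is a normal scheme. It defines a lattice $\lambda(\Cc)$ in the line $H^0(E,\Omega^1)$, and we write $d_{ij}(\Cc)$ for the intersection number of $s_i$ and $s_j$.

\begin{slem}\label{lattice}
Two models with the same lattice are isomorphic, by an isomorphism extending the identity of $E$.
\end{slem}

\begin{proof}
Let $\Cc$ be a model and $\eta$ a generator of its lattice. The cubic $\Cc_i$ is given by a Weierstrass equation for $(E,s_i)$, with coefficients in $R$ and invariant differential $\eta$. Two such equations differ by a substitution $(u,r,s,t)$ with $u=1$. The transformation formulas for $b_6$ and $b_8$ show that $r\in R$, and those for $a_2$ and $a_6$ then show that $s,t\in R$ (see the proof of \cite{Si}~VII.1.3). So $\Cc_i$ depends only on the lattice.

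By~\ref{contraction}, the local ring of $\Cc$ at the generic point of the special component through $s_i$ dominates the local ring of $\Cc_i$ at the generic point of its special fibre. Both are discrete valuation rings of $K(E)$, so they are equal. Thus the lattice determines the valuations attached to all the components of the special fibre. By normality it determines the submodules $H^0(\Cc,\Oc(j\sum s_i))$ of $K(E)$. Since $\sum s_i$ is ample, it determines $\Cc$.
\end{proof}

The next lemma is a form of the contraction step of \cite{Sm}, and of the rescaling used in \cite{LP}.

\begin{slem}\label{zoom}
Let $\Cc$ be a model whose special fibre has exactly $l$ distinct marked points. There is a model $\Cc'$ with special fibre $\Gamma_l$ such that
$$\lambda(\Cc')=\varpi^{-1}\lambda(\Cc),\qquad d_{ij}(\Cc')=\max(d_{ij}(\Cc)-1,0).$$
\end{slem}

\begin{proof}
Choose among the $s_i$ disjoint sections $q_1,\dots,q_l$, and let $Q$ be their sum. It is an ample divisor. Put $F_j=H^0(\Cc,\Oc(jQ))$ and $\Sc=\bigoplus_{j\ge0}F_j$. The $F_j$ are free and commute with base change. Let $z\in\Sc_1$ be the function $1$, let $w$ be a new variable of degree one, and set
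$$\Cc'=\Proj\ \Sc[w]/(z-\varpi w).$$
Since $z$ is not a zero divisor modulo $\varpi$, this scheme is flat over $R$. Its generic fibre is $E$.

Let $\eta$ generate $\lambda(\Cc)$, and let $z_a$ be a local equation of $q_a$ such that $dz_a=\eta$ along $q_a$. The ideal $\Sc_+$ vanishes at a single point $o$ of $\Cc'$. The complement of $o$ is the hypersurface $z=\varpi w$ in the total space of $\Oc(Q)$. It is smooth over $R$, and its special fibre consists of $l$ affine lines with coordinates $u_a=z_a/\varpi$.

On the chart $w\ne0$, the special fibre is the spectrum of $\bigoplus_j(F_j/F_{j-1})\otimes k$. Taking the coefficients of the $z_a^{-j}$ identifies the part of degree $j$ with $k^l$ for $j\ge2$. For $j=1$ it gives the hyperplane of vectors with sum zero, by the residue theorem. This is the ring defined by \eqref{eq-star}, with $t_a=1/u_a$. Hence the special fibre of $\Cc'$ is $\Gamma_l$.

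Every $s_i$ meets some $q_a$, so it lifts to a section of $\Cc'\setminus\{o\}$, and each branch contains one of the $q_a$. The two formulas follow from $z_a=\varpi u_a$.
\end{proof}

\begin{sprop}\label{proper}
The algebraic space $W$ is proper over $\Z$.
\end{sprop}

\begin{proof}
It is enough to check the valuative criteria of separatedness and properness for discrete valuation rings whose generic point maps to the dense open subspace $M_{1,n}$, and we may extend the ring (\cite{St}, Tags 0E95 and 0CQM). So we may assume that $E$ has semistable reduction. In its minimal regular model, contract the components which meet no $s_i$. We get a model $\Cc^{(0)}$ whose special fibre is smooth or a polygon.

Applying~\ref{zoom} repeatedly gives models $\Cc^{(r)}$, $r\ge0$, with lattices $\varpi^{-r}\lambda(\Cc^{(0)})$. The lattice of any model is of this form: indeed $c_4$ and $\Delta$ are integral on every model, and one of them is a unit on $\Cc^{(0)}$. By~\ref{lattice} there are no other models.

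Let $l_r$ be the number of distinct marked points in the special fibre of $\Cc^{(r)}$. This sequence is non-decreasing and eventually equal to $n$. By~\ref{classification}, the model $\Cc^{(r)}$ belongs to $W(R)$ if and only if $l_r\ge5$ and either $r=0$ or $l_{r-1}\le4$. This holds for exactly one $r$.
\end{proof}

\subsection{Projectivity}

For a subset $S$ of $\{0,\dots,n-1\}$ with at least two elements, let $D_S\subset W$ be the locus where the $s_i$, $i\in S$, coincide. We denote by
$$\rho:X_n\longrightarrow W$$
the space obtained by blowing up the strict transforms of the $D_S$ one after the other, in order of decreasing $|S|$. By~\ref{diagonals}, all the centres are smooth over $\Z$. So $X_n$ is smooth and proper over $\Z$, and its fibres are geometrically irreducible because those of $M_{1,n}$ are. The same lemma provides divisors $E_S$ on $X_n$ such that
\begin{equation}\label{eq-pullback}
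\rho^*D_{ij}=\sum_{S\supseteq\{i,j\}}E_S .
\end{equation}

\begin{sthm}\label{projective}
The algebraic space $X_n$ is a projective scheme over $\Z$.
\end{sthm}

\begin{proof}
\step{The sheaves $H_{ij}$}
Put $H_{ij}=\lambda(D_{ij})$. We say that a pair $\{i,j\}$ is \emph{admissible} at a geometric point of $W$ if the curve is not a star, or if $s_i$ and $s_j$ lie on the same branch. Pull back by $s_j$ the sections $\psi_2^8$ and $\psi_3^3$ attached to $s_i$, and multiply $c_4^6$ and $\Delta^2$ by the canonical section of $\Oc(24D_{ij})$. This gives four sections of $H_{ij}^{24}$. By~\ref{contraction} they generate it wherever $\{i,j\}$ is admissible.

\step{Two semiample sheaves}
For $c\in\{4,5\}$ consider on $X_n$ the invertible sheaf
$$L_c=\lambda^{n-c}\Bigl(\sum_S(|S|-1)E_S\Bigr).$$
Let $F$ be a forest with vertex set $\{0,\dots,n-1\}$ and $c$ connected components, so with $n-c$ edges. Let $e_F(S)$ be the number of its edges contained in $S$. We have $e_F(S)\le|S|-1$, with equality if and only if $F$ induces a tree on $S$. By~\eqref{eq-pullback},
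\begin{equation}\label{eq-forest}
L_c\simeq\Bigl(\bigotimes_{\{i,j\}\in F}\rho^*H_{ij}\Bigr)(R_F),\qquad R_F=\sum_S\bigl(|S|-1-e_F(S)\bigr)E_S\ \ge\ 0 .
\end{equation}
Let $x$ be a geometric point of $X_n$. We say that $F$ is \emph{adapted} to $x$ if its edges are admissible at $\rho(x)$ and $x\notin R_F$.

Such forests exist. By~\ref{diagonals}, any two sets $S$ with $x\in E_S$ are disjoint or contained in one another. Going from the smallest of these sets to the largest, we add edges inside each of them until it carries a tree. These edges join points which coincide at $\rho(x)$. They are therefore admissible, and the forest obtained has at least five components. Since a star in $W$ has at most four branches, we can go on adding admissible edges until $c$ components are left.

For $c=4$ we can moreover arrange that $F$ contains a given admissible pair $\{i,j\}$. If this pair lies in one of the sets $S$, use it as the first edge added for the smallest such set. Otherwise use it as the first edge of the last stage.

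It follows from \eqref{eq-forest} that $L_4^{24}$ and $L_5^{24}$ are generated by their global sections. They define a morphism $f:X_n\to\PP$ to a product of two projective spaces over $\Z$.

\step{A curve contracted by $f$ is contracted by $\rho$}
Let $B$ be a smooth complete connected curve over an algebraically closed field $k$, and let $B\to X_n\otimes k$ be a morphism whose composite with $f$ is constant. Then $L_4$ and $L_5$ have degree zero on $B$, and so has $\lambda=L_4\otimes L_5^{-1}$.

We first show that two sections $s_i$, $s_j$ coincide either everywhere or nowhere on $B$. If $\{i,j\}$ is admissible at the generic point of $B$, take an adapted forest containing it, with $c=4$. All the factors in \eqref{eq-forest} have non-negative degree on $B$, so they have degree zero. Hence $D_{ij}$ has degree zero, which proves the assertion. If $\{i,j\}$ is not admissible, $\kappa_i(s_j)$ is the singular point of $C_i$ generically, hence everywhere, and the two sections never meet.

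For $s_j\neq s_i$, the values at $s_j$ of the functions $\psi_2,\psi_3$ attached to $s_i$ are thus sections of $\lambda^3$ and $\lambda^8$ on $B$. These sections, together with $c_4$ and $\Delta$, are not all zero: on a star, two distinct marked points lie on the same branch. So $\lambda|_B$ has finite order. After replacing $B$ by a finite cover, we choose a generator $\eta$ of $\lambda|_B$, and all these sections become constants.

The values of $c_4$ and $\Delta$ leave finitely many possibilities for the isomorphism class of $(C_i,\eta)$. One of the functions $\psi_2,\psi_3$ on $C_i$ is not constant, so their values leave finitely many possibilities for each $\kappa_i(s_j)$. By~\ref{contraction}~(i), these data for all $i$ give the distribution of the marked points among the components, and their positions on each component. For a star they give the differences $u_a(s_j)-u_a(s_i)$. Hence they determine the pointed curve, up to the finitely many ways of arranging the sides of a polygon. Therefore $B(k)$ has finite image in $W(k)$.

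\step{Conclusion}
Let $Z$ be the image of $(f,\rho):X_n\to\PP\times W$. It is proper over $\PP$ by~\ref{proper}, and quasi-finite over $\PP$ by the previous step. So it is finite over $\PP$, and it is a projective scheme. As $\rho$ is a composite of blow-ups, $X_n$ carries an invertible sheaf which is ample relative to $W$, hence relative to $Z$. Thus $X_n$ is projective.
\end{proof}

\section{Around the Kodaira--Spencer class}\label{sec-ks}

By~\ref{injective}, the Hodge cohomology of $W$ injects into that of $X_n$, over $\Z$ as well as over $\Fp$. We may therefore work on $W$. We take $s_0$ as origin, and we write $\Lambda=\Z^{n-1}$, with basis $e_1,\dots,e_{n-1}$.

\subsection{Construction of the torsion classes}\label{par-classes}

For a Weierstrass cubic $\pi:E\to S$ we have $R^1\pi_*\Oc_E=\lambda^{-1}$. The origin splits the Leray spectral sequence, so that
$$H^1(E,\pi^*\lambda)=H^1(S,\lambda)\oplus H^0(S,\Oc_S).$$
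Let $\eps$ be the class $(0,1)$. Its formation commutes with base change. We apply this to the cubic $C_0\to W$, and pull back along the sections $\kappa_0\circ s_i$. This gives classes
$$\eps_i\in H^1(W,\lambda),\qquad 1\le i\le n-1,$$
defined on the whole of $W$, including the locus of stars. Let
\begin{equation}\label{eq-F}
0\to\lambda^2\to\Fc\to\Lambda\otimes\lambda\to0
\end{equation}
be an extension of locally free sheaves on $W$ with class $(\eps_1,\dots,\eps_{n-1})$.

We now relate $\Fc$ to differential forms. Let $\pi:\Ec\to\Mbar$ be the universal curve over the stack of smooth or nodal Weierstrass cubics. With logarithmic poles along $\Delta=0$, there is an exact sequence
\begin{equation}\label{eq-log}
0\to\pi^*\Omega^1_{\Mbar}(\log)\to\Omega^1_{\Ec}(\log)\to\pi^*\lambda\to0 .
\end{equation}
Its connecting homomorphism gives the Kodaira--Spencer isomorphism $\lambda^2\simeq\Omega^1_{\Mbar}(\log)$ (\cite{DR}~VI.4.5, \cite{KM}~10.13). With this identification, the class of \eqref{eq-log} is an element of $H^1(\Ec,\pi^*\lambda)$ whose second component is $1$. The sequence splits along the origin, so this class is $\eps$.

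Let $W'\subset W$ be the complement of the locus of stars. The section $\kappa_0\circ s_i$ defines a morphism $\phi_i:W'\to\Ec$, and all the $\phi_i$ lie over the same morphism to $\Mbar$. By what precedes, the restriction of \eqref{eq-F} to $W'$ is isomorphic to the sum of the extensions $\phi_i^*\Omega^1_\Ec(\log)$ amalgamated along $\lambda^2$. We fix such an isomorphism. Pulling back forms by the $\phi_i$ then gives a homomorphism
$$\varphi:\Fc\longrightarrow\Omega^1_W\qquad\text{over the open subspace }\Delta\ne0 .$$

\begin{slem}\label{extension}
For every $a$, the homomorphism $\Delta\cdot\bigwedge^a\varphi$ extends to a homomorphism on $W$
$$\mu:\textstyle\bigwedge^a\Fc\otimes\lambda^{-12}\longrightarrow\Omega^a_W .$$
\end{slem}

\begin{proof}
The space $W$ is regular and both sheaves are locally free. It is therefore enough to extend at the generic point of each component of the divisor $\Delta=0$. By~\ref{smooth-space} such a point lies in $W'$. Let $t$ be a local equation of the component.

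\'Etale locally, $\Omega^1_\Ec(\log)$ is generated by regular forms and by forms $dg/g$, where $g$ divides $\Delta$. The pullback of $dg/g$ is the sum of an integer multiple of $dt/t$ and a regular form. Hence an exterior product of forms in the image of $\varphi$ has at most a simple pole along $t=0$. As $t$ divides $\Delta$, the lemma follows.
\end{proof}

Fix $m\ge2$ with $2m+11\le n$, and take $a=m+11$. From \eqref{eq-F} we get an exact sequence
\begin{equation}\label{eq-wedge}
0\to\textstyle\bigwedge^{m+10}\Lambda\otimes\lambda^{m}\xrightarrow{\ \alpha\ }\bigwedge^{m+11}\Fc\otimes\lambda^{-12}\to\bigwedge^{m+11}\Lambda\otimes\lambda^{m-1}\to0 .
\end{equation}
Let $\iota_i$ be the contraction of $\bigwedge^\bullet\Lambda$ with the $i$-th coordinate form. On $\bigoplus_b\bigwedge^\bullet\Lambda\otimes H^b(W,\lambda^b)$ define operators
$$\delta_i(e\otimes y)=\iota_i(e)\otimes(\eps_i\cup y),\qquad\delta=\delta_1+\dots+\delta_{n-1}.$$
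Two local splittings of \eqref{eq-F} differ by a \v Cech cocycle representing $(\eps_i)$. Taking exterior powers shows that the connecting homomorphism of \eqref{eq-wedge} is $\delta$. For $i\ne j$, both $\iota_i,\iota_j$ and $\eps_i,\eps_j$ anticommute, so $\delta_i$ and $\delta_j$ commute. Moreover $\delta_i^2=0$, because $\iota_i^2=0$.

Let $I\subset\{1,\dots,n-1\}$ be a subset with $2m+10$ elements, and let $e_I$ be the exterior product of the $e_i$, $i\in I$. For $J\subset I$ and $b\geq0$ put
$$v_{I,J}=\Bigl(\prod_{j\in J}\delta_j\Bigr)(e_I\otimes1),\qquad v_{I,b}=\sum_{|J|=b}v_{I,J}\ \in\ \textstyle\bigwedge^{2m+10-b}\Lambda\otimes H^b(W,\lambda^b).$$
Then $\delta v_{I,J}=\sum_{j\in I\setminus J}v_{I,J\cup\{j\}}$, and therefore
\begin{equation}\label{eq-divided}
\delta\,v_{I,m-1}=m\,v_{I,m}.
\end{equation}

\begin{sprop}\label{killed}
The class $\xi_I=\mu(\alpha(v_{I,m}))\in H^m(W,\Omega^{m+11})$ is killed by $m$.
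\end{sprop}

\begin{proof}
This follows from \eqref{eq-divided}, since $\alpha\circ\delta=0$ in the cohomology sequence of \eqref{eq-wedge}.
\end{proof}

\subsection{Restriction to the Tate curve}\label{par-tate}

Let $R=\Z((q))$ and $\theta=q\,d/dq$. Let $T$ be the Tate curve over $R$, with its canonical differential $\omega$. We use the following facts (\cite{Ka}, Appendix~1). The discriminant of $(T,\omega)$ is $\Delta(q)=q\prod_j(1-q^j)^{24}$, which is a unit of $R$. The Kodaira--Spencer map sends $\omega^2$ to $\pm dq/q$. The module $H^1_{\rm dR}(T/R)$ has a basis $\omega,\omega'$ in which the Gauss--Manin connection is given by
\begin{equation}\label{eq-gm}
\nabla_\theta\,\omega=\omega',\qquad\nabla_\theta\,\omega'=0 .
\end{equation}
In particular $\omega'$ maps to $\pm\eps$ in $H^1(T,\Oc)$.

Let $A=T^{n-1}$. We denote by $\Oh^\bullet$ the quotient of $\Omega^\bullet_{A/\Z}$ by the ideal generated by the kernel of the map $\Omega^1_{R/\Z}\to R\,dq/q$, $dg\mapsto\theta(g)\,dq/q$. It is a complex of locally free sheaves, and there is an exact sequence
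\begin{equation}\label{eq-hat}
0\to\Omega^{\bullet-1}_{A/R}\xrightarrow{\ dq/q\,\wedge\ }\Oh^\bullet\to\Omega^\bullet_{A/R}\to0 .
\end{equation}

Let $A^\circ\subset A$ be the open set of points $(x_1,\dots,x_{n-1})$ such that at least five of $0,x_1,\dots,x_{n-1}$ are distinct. There is a tautological morphism $g:A^\circ\to W$, which lands in the locus $\Delta\neq0$. The complement of $A^\circ$ has codimension $n-4$ in every fibre of the regular scheme $A$. By depth, for every locally free sheaf $\mathcal V$ on $A$,
\begin{equation}\label{eq-depth}
H^b(A,\mathcal V)\xrightarrow{\ \sim\ }H^b(A^\circ,\mathcal V)\qquad\text{for }b\le n-6 .
\end{equation}
The same holds modulo a prime. Note that $m\le n-6$.

We trivialize $g^*\lambda$ by $\omega$. Then $g^*\eps_i$ comes from a generator of $H^1(T,\Oc)$ through the $i$-th projection. By the K\"unneth formula, for $b\le n-6$ the products of $b$ distinct $\eps_i$ form an $R$-basis of $H^b(A^\circ,\Oc)$. Finally $\varphi$ induces a map $g^*\Fc\to\Oh^1$. It sends the generator of $\lambda^2$ to $\pm dq/q$, and on the quotient it sends $e_i$ to the pullback $\omega_i$ of $\omega$ by the $i$-th projection. So it is an isomorphism, under which $\mu$ becomes multiplication by $\Delta(q)$.

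\begin{proof}[Proof of Theorem~\ref{thm-torsion}]
In view of~\ref{projective}, \ref{killed} and~\ref{injective}, it remains to prove the following: if $\sum_Ic_I\xi_I=0$ with $c_I\in\Z$, then $m$ divides every $c_I$.

Pull this relation back to $H^m(A^\circ,\Oh^{m+11})$ and divide by $\Delta(q)$. The cohomology sequence of \eqref{eq-wedge} on $A^\circ$ gives an element $u$ of $\bigwedge^{m+11}\Lambda\otimes H^{m-1}(A^\circ,\Oc)$ such that
$$\sum_Ic_I\,v_{I,m}=\delta u .$$
Grade these free modules by $\Z^{n-1}$, giving both $e_i$ and $\eps_i$ the $i$-th basis vector as degree. The operator $\delta$ preserves the degree. In the degree given by the characteristic function of $I$, the $v_{I,J}$ form a basis. If $u_I$ is the component of $u$ in this degree, then $c_Iv_{I,m}=\delta u_I$. Hence, by \eqref{eq-divided},
$$\delta(m\,u_I-c_I\,v_{I,m-1})=0 .$$

Now $\delta$ is injective on the span of the $v_{I,J}$ with $|J|=m-1$. Indeed its matrix is that of the operator $U$ which sends a subset of $I$ to the sum of the subsets obtained by adding one element. On subsets with $m-1$ elements we have the classical identity
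$$U^tU-UU^t=\bigl(|I|-2(m-1)\bigr)\mathrm{id}=12\,\mathrm{id}.$$
So $U^tU$ is positive definite and $U$ is injective over $\Z$, hence over the flat $\Z$-algebra $R$.

Thus $m\,u_I=c_I\,v_{I,m-1}$. Comparing coefficients gives $c_I\in mR\cap\Z=m\Z$.
\end{proof}

\subsection{The Hodge--de Rham spectral sequence}

In this paragraph $p$ is a prime with $2p+11\le n$. We take $m=p$ and reduce all the preceding objects modulo $p$, without changing the notation. So $A$ is now an abelian variety over $K=\Fp((q))$.

By the K\"unneth formula, $H^*_{\rm dR}(A/K)$ has a basis consisting of the square-free monomials in the classes $\omega_i,\omega_i'$. The $a$-th step of the Hodge filtration is spanned by the monomials containing at least $a$ of the $\omega_i$.

\begin{slem}\label{horizontal}
If $s\in H^*_{\rm dR}(A/K)$ satisfies $\nabla_\theta s=0$, then $\theta$ kills all the coordinates of $s$ in this basis.
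\end{slem}

\begin{proof}
By \eqref{eq-gm} we have $\nabla_\theta=\theta+N$, where $\theta$ acts on the coordinates and $N=N_1+\dots+N_{n-1}$. Here $N_i$ acts on the $i$-th K\"unneth factor; it sends $\omega_i$ to $\omega_i'$ and kills $1$, $\omega_i'$ and $\omega_i\omega'_i$. The $N_i$ are commuting matrices of square zero with entries in $\Fp$. So $N$ commutes with $\theta$, and $N^p=0$. On the other hand $\theta^p=\theta$ on $K$. From $\theta s=-Ns$ we get
$$\theta s=\theta^ps=(-N)^ps=0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-hdr}]
Suppose that the spectral sequence of $X_n\otimes\Fp$ degenerates at $E_1$. The spectral sequence of $W_{\Fp}$ maps to it, injectively on $E_1$ by~\ref{injective}. By induction on the page, it degenerates too.

Choose a subset $I$ as in~\ref{par-classes}. Modulo $p$, relation \eqref{eq-divided} reads $\delta v_{I,p-1}=0$. So $v_{I,p-1}$ lifts to a class in $H^{p-1}(W_{\Fp},\bigwedge^{p+11}\Fc\otimes\lambda^{-12})$. Let
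$$\zeta\in H^{p-1}(W_{\Fp},\Omega^{p+11})$$
be the image under $\mu$ of such a lift. By~\ref{par-tate}, the image of $\zeta$ in $H^{p-1}(A^\circ,\Omega^{p+11}_{A/K})$ is $\Delta(q)\,v_{I,p-1}$.

By degeneration, $\zeta$ lifts to $\mathbb H^{2p+10}(W_{\Fp},\Omega^{\ge p+11})$. Pull this lift back to $A^\circ$. By \eqref{eq-depth}, applied in degrees $b\le p$, the restriction
$$\mathbb H^{2p+10}(A,\Oh^{\ge p+11})\longrightarrow\mathbb H^{2p+10}(A^\circ,\Oh^{\ge p+11})$$
is bijective. So our class extends to $A$. Let $s$ be its image in $H^{2p+10}_{\rm dR}(A/K)$.

The Gauss--Manin connection is the connecting homomorphism of \eqref{eq-hat} (\cite{KO}), and $s$ comes from the cohomology of $\Oh^\bullet$. Hence $\nabla_\theta s=0$. On the other hand $s$ lies in step $p+11$ of the Hodge filtration, and its image in the graded quotient is $\Delta(q)\,v_{I,p-1}$. So one of its coordinates is $\pm\Delta(q)$. Since $\theta\Delta(q)=q+\cdots$ is not zero in $K$, this contradicts~\ref{horizontal}.
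\end{proof}

\begin{srem}
By the Cartier isomorphism and a count of dimensions, the conjugate spectral sequence of $X_n\otimes\Fp$ does not degenerate either. In particular the Frobenius pushforward of its de Rham complex is not the direct sum of its shifted cohomology sheaves.
\end{srem}

\section{Some examples}\label{sec-ex}

\subsection{Blow-ups of projective space}

\begin{sprop}
Let $\Sigma$ be a finite set of primes. There is a smooth projective $\Z$-scheme $P$, obtained from some $\PP^N_\Z$ by blowing up one smooth centre, with the following property. For every $p\in\Sigma$, the Hodge--de Rham spectral sequence of $P_{\Fp}$ does not degenerate at $E_1$, and the Hodge numbers of $P_{\Fp}$ differ from those of $P_\Q$.
\end{sprop}

\begin{proof}
Choose $n\geq5$ with $n\ge2p+11$ for all $p\in\Sigma$. Embed $X_n$ in $\PP^N_\Z$ with codimension $c\ge2$, and let $P$ be the blow-up along $X_n$. For a smooth proper variety $V$, let $d(V)\ge0$ be the total dimension of its Hodge cohomology minus that of its de Rham cohomology. The blow-up formulas for these two theories (see \cite{AZ}) give
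$$d(P_{\Fp})=(c-1)\,d(X_n\otimes\Fp),$$
and this is positive by Theorem~\ref{thm-hdr}. As recalled in the introduction, non-degeneration forces the Hodge numbers to jump.
\end{proof}

\subsection{The geometric genus of a Hilbert square}

\begin{sprop}\label{hilb}
Let $X$ be a smooth projective $\Z$-scheme of odd relative dimension $d\ge3$, and let $\gamma=h^0(X_\Q,\Omega^d)$. Let $Y$ be the Hilbert scheme of subschemes of length two of $X$ over $\Z$. Then $Y$ is smooth and projective of relative dimension $2d$, and
$$h^0(Y_\Q,\Omega^{2d})=\binom{\gamma}{2},\qquad h^0(Y_{\mathbb F_2},\Omega^{2d})\ge\binom{\gamma+1}{2}.$$
\end{sprop}

\begin{proof}
Recall the local description of $Y$. In suitable \'etale coordinates $y,x_2,\dots,x_d$ on $X$, a subscheme of length two has equations
$$y^2-sy+t=0,\qquad x_i=a_i+b_iy,$$
and $s,t,a_i,b_i$ are \'etale coordinates on $Y$. The universal subscheme $\tau:B\to Y$ has coordinates $y$, $y'=s-y$, $a_i$, $b_i$. It is the blow-up $\beta:B\to X\times X$ of the diagonal, with exceptional divisor $D=\{y=y'\}$. The involution $\sigma$ exchanging the two factors exchanges $y$ and $y'$.

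The Jacobian of $(y,y')\mapsto(y+y',yy')$ is $y-y'$. Hence, $\sigma$-equivariantly,
$$\tau^*\Omega^{2d}_Y=\Omega^{2d}_B(-D)=\beta^*\Omega^{2d}_{X\times X}\bigl((d-2)D\bigr).$$
Over any field $k$, the element $y-y'$ is not a zero divisor, so the $\sigma$-invariants of $\tau_*\Oc_B=\Oc_Y\oplus\Oc_Y\,y$ are reduced to $\Oc_Y$. Since $d\geq2$ and $D$ is exceptional, we obtain
$$H^0(Y_k,\Omega^{2d})=\bigl(H^0(X_k,\Omega^d)\otimes H^0(X_k,\Omega^d)\bigr)^\sigma .$$
As $d$ is odd, $\sigma$ acts by $\eta\otimes\eta'\mapsto-\eta'\otimes\eta$. The invariants are the alternating tensors if $k=\Q$, and the symmetric tensors if $k=\mathbb F_2$. We conclude because $h^0(X_{\mathbb F_2},\Omega^d)\ge\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-genus}]
Take $X=X_{11}$. For $n=11$ the sheaf $\bigwedge^{11}\Fc\otimes\lambda^{-12}$ is trivial. So~\ref{extension} gives a global $11$-form on $W$, which is non-zero by~\ref{par-tate}. Hence $\gamma\ge1$, and by~\ref{hilb} the geometric genus of $Y$ jumps at $2$. By Serre duality $h^{22}(Y_{\mathbb F_2},\Oc)>h^{22}(Y_\Q,\Oc)$. Since $H^{22}(Y,\Oc_Y)$ commutes with base change, it has non-zero $2$-torsion.
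\end{proof}

\appendix

\section{Blow-ups}

We collect here two standard facts, in the form in which they were used above: for algebraic spaces, and over $\Z$.

\subsection{Blowing up the diagonals}

The following construction is that of Fulton and MacPherson \cite{FM} and of De Concini and Procesi \cite{DP}.

\begin{slem}\label{diagonals}
Blow up the strict transforms of the $D_S\subset W$ in order of decreasing $|S|$. Then every centre is smooth over $\Z$. Let $E_S$ be the (possibly empty) divisor of $X_n$ arising from the centre indexed by $S$. Then \eqref{eq-pullback} holds. If $E_S$ and $E_{S'}$ meet, then $S$ and $S'$ are disjoint or one contains the other.
\end{slem}

\begin{proof}
For a finite set $S$, let $V_S$ be the quotient of $\A^S$ by the diagonal translations. We prove by induction that, at each stage and \'etale locally at each geometric point $x$, there are a partition $S_1,\dots,S_r$ of the indices and a smooth morphism to
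$$\A^e\times V_{S_1}\times\dots\times V_{S_r}$$
which sends $x$ to the origin and has the following properties.
\begin{itemize}
\item[--] The divisors $E_S$ already created which pass through $x$ are the inverse images of the coordinate hyperplanes of $\A^e$.
\item[--] Any two of their index sets are disjoint or contained in one another, and each is a union of sets $S_a$.
\item[--] The remaining strict transforms which pass through $x$ are those indexed by the subsets of the $S_a$. They are the inverse images of the corresponding diagonals.
\end{itemize}

On $W$, take the partition given by the coincidences of the marked points at $x$, and choose one index in each part. Near $x$, the space $W$ is open in a fibre power of the smooth locus of the universal curve over $W_r$. Choose an \'etale coordinate $z$ on this curve near each of the $r$ points. The differences $z(s_i)-z(s_j)$ within the parts define the required morphism.

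If the next centre passes through $x$, then by maximality its index set is some $S=S_a$, and it is the inverse image of the origin of $V_S$. So it is smooth, and transversal to the earlier divisors. Blowing it up replaces $V_S$ by the tautological line bundle over the projective space of lines in $V_S$. A point of this projective space defines a partition of $S$ into at least two parts. Take as fibre coordinate $t$ the difference of two coordinates from different parts. Then $t$ and the ratios $(z_i-z_j)/t$, for $i$ and $j$ in the same part, give the new smooth morphism. Finally the equation of the strict transform of $D_{ij}$ is divisible by $t$ exactly once if $i,j\in S$, and not at all otherwise. This gives \eqref{eq-pullback}.
\end{proof}

\subsection{Hodge cohomology of a blow-up}

\begin{slem}\label{injective}
Let $V$ be an algebraic space, smooth of relative dimension $n$ over $\Z$ or over a field. Let $\rho:V'\to V$ be a composite of blow-ups along smooth centres. Then $\rho^*:H^b(V,\Omega^a)\to H^b(V',\Omega^a)$ is injective for all $a$ and $b$.
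\end{slem}

\begin{proof}
We may assume that $\rho$ is a single blow-up, with centre of codimension $c$ and exceptional divisor $D$. Then $\Omega^n_{V'}=\rho^*\Omega^n_V((c-1)D)$. The transpose of $\rho^*\Omega^{n-a}_V\to\Omega^{n-a}_{V'}$ is therefore a homomorphism
$$\Omega^a_{V'}\longrightarrow\rho^*\Omega^a_V\bigl((c-1)D\bigr).$$
Its composite with $\rho^*\Omega^a_V\to\Omega^a_{V'}$ is the natural inclusion, as one checks away from $D$. Now $R\rho_*\Oc(jD)=\Oc_V$ for $0\le j\le c-1$. By the projection formula, this inclusion induces an isomorphism on cohomology, both sides being identified with $H^b(V,\Omega^a)$.
\end{proof}

A blow-up along a centre which is smooth over $\Z$ commutes with reduction modulo $p$. So the lemma applies both to $X_n\to W$ and to its fibres.

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{Ab} V.~A. Abrashkin, \emph{Modular representations of the Galois group of a local field, and a generalization of the Shafarevich conjecture}, Math. USSR Izv. 35 (1990).

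\bibitem{AZ} P. Achinger and M. Zdanowicz, \emph{Some elementary examples of non-liftable varieties}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{BMP} F. Bernasconi, G. Martin and Zs. Patakfalvi, \emph{On surfaces with smooth projective models over $\Z$}, arXiv:2601.13277.

\bibitem{BMS} B. Bhatt, M. Morrow and P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem{BB} V. Blankers and S. Bozlee, \emph{On compactifications of $M_{g,n}$ with colliding markings}, Selecta Math. 30 (2024).

\bibitem{DP} C. De Concini and C. Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. 1 (1995).

\bibitem{De68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem{De69} P. Deligne, \emph{Formes modulaires et repr\'esentations $\ell$-adiques}, S\'eminaire Bourbaki, expos\'e 355 (1969).

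\bibitem{DI} P. Deligne and L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in Lecture Notes in Math. 349, Springer, 1973.

\bibitem{Fo} J.-M. Fontaine, \emph{Sch\'emas propres et lisses sur $\Z$}, in Proceedings of the Indo-French Conference on Geometry (Bombay, 1989), Hindustan Book Agency, 1993.

\bibitem{FM} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).

\bibitem{Ka} N. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.

\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.

\bibitem{KO} N. Katz and T. Oda, \emph{On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. 8 (1968).

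\bibitem{LP} Y. Lekili and A. Polishchuk, \emph{A modular compactification of $\mathcal M_{1,n}$ from $A_\infty$-structures}, J. reine angew. Math. 755 (2019).

\bibitem{Ma} B. Mazur, \emph{Arithmetic on curves}, Bull. Amer. Math. Soc. 14 (1986).

\bibitem{Pe} A. Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem{Sch} S. Schr\"oer, \emph{There is no Enriques surface over the integers}, Ann. of Math. 197 (2023).

\bibitem{Si} J. Silverman, \emph{The arithmetic of elliptic curves}, second edition, Graduate Texts in Math. 106, Springer, 2009.

\bibitem{Sm} D.~I. Smyth, \emph{Modular compactifications of the space of pointed elliptic curves I}, Compos. Math. 147 (2011).

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Suh} J. Suh, \emph{Plurigenera of general type surfaces in mixed characteristic}, Compos. Math. 144 (2008).

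\end{thebibliography}
\end{document}
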